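\documentclass[10pt]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{remark}
\newtheorem*{example}{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Kth}{\mathcal{K}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\tr}{\operatorname{tr}}

\title{On the K-theory of full group $C^*$-algebras:\\
the general linear groups over $\R$ and $\C$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent The Connes-Kasparov isomorphism computes the K-theory of the reduced
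$C^*$-algebra of a real reductive group. In the presence of property (T), the
full $C^*$-algebra has more K-theory, which Dirac operators do not reach. Higson
and Afgoustidis proved the Connes-Kasparov isomorphism by cutting the reduced
algebra into pieces that lowest $K$-types make commutative. We carry their
method over to the whole unitary dual, and compute the K-theory of the full
$C^*$-algebras of $GL(n,\R)$ and $GL(n,\C)$ for every $n$. It is torsion-free.
Its non-tempered part is built from characters, Speh representations and Bott
classes on complementary series. We also determine the exponents $p$ for which
the $L^{p+}$-completion has the K-theory of the reduced algebra.
\end{abstract}

\section{Introduction}

The unitary dual $\widehat G$ of a real reductive group $G$ is the spectrum of
the full $C^*$-algebra $C^*(G)$. The tempered dual is a closed subset, and is the
spectrum of the reduced algebra $C^*_r(G)$. These spaces are seldom Hausdorff,
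and the operator K-theory of the two algebras serves as a substitute for their
topological K-theory. Write $\Kth=\Kth_0\oplus\Kth_1$ for operator K-theory. This
note is about the map
\begin{equation}\label{reg}
\Kth(C^*(G))\longrightarrow \Kth(C^*_r(G))
\end{equation}
induced by the regular representation, and above all about its kernel, which
reflects the topology of the non-tempered part of $\widehat G$.

\paragraph{The Connes-Kasparov isomorphism and property (T).}
The target of \eqref{reg} is well understood. For connected $G$, Dirac induction
describes it in terms of the representations of a maximal compact subgroup $K$
\cite{Wassermann,Lafforgue}. Since Dirac induction factors through $C^*(G)$, the
map \eqref{reg} is onto. It is an isomorphism for K-amenable groups, such as
$SO_0(n,1)$ and $SU(n,1)$ \cite{Kasparov,JK}. But if $G$ is noncompact and has
property (T), the trivial representation is isolated, and the corresponding
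projection gives a nonzero element of the kernel. This happens for every simple
group of real rank at least two. The Connes-Kasparov isomorphism says nothing
about the rest of the kernel.

\paragraph{Previous work on the full algebra.}
The study of the topology of $\widehat G$ through characters goes back to Fell
\cite{Fell} and Mili\v{c}i\'c \cite{Milicic}. Tadi\'c \cite{Tadic87} described
that topology for $p$-adic general linear groups in terms of the ends of
complementary series. On the K-theory side, the closest work known to us is
Pierrot's note \cite{Pierrot}, which brings parabolic induction to bear on the
K-theory of full $C^*$-algebras. We know of no calculation of the kernel of
\eqref{reg} for a series of groups of unbounded real rank. We shall give one for
$GL(n,\R)$ and $GL(n,\C)$, claiming no novelty when $n\le3$.

\paragraph{The method of lowest $K$-types.}
In their work on the Mackey analogy, Higson \cite{Higson} (for complex groups)
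and Afgoustidis \cite{Afg} (for real groups) filter $C^*_r(G)$ by ideals. A
lowest $K$-type has multiplicity one, so it provides on each subquotient a
projection which has rank one in every irreducible representation. The
subquotient is then Morita-equivalent to the algebra of functions on a space of
parameters, and what remains is a matter of exact sequences and homotopies.

The multiplicity-one property does not depend on temperedness, and this is our
starting point. Two new difficulties appear. There is no longer a motion group
with the same K-theory to compare with, so the connecting maps have to be
computed. And some of them are nonzero, including maps between representations
with different lowest $K$-types.

\paragraph{The general linear groups.}
Let $F$ be $\R$ or $\C$ and put $G_n=GL(n,F)$. Let $\nu=|\det|_F$, where
$|z|_\C=z\bar z$, and denote normalized parabolic induction by $\times$. The
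\emph{degree} of a representation of $G_n$ is $n$. Let $\D$ be the set of
discrete series representations (modulo the center) of the groups $G_n$ that are
trivial on positive scalars:
\begin{itemize}
\item for $F=\C$, these are the characters $(z/|z|)^k$ of $G_1$, $k\in\Z$;
\item for $F=\R$, they are the characters $1$ and $\sgn$ of $G_1$, and the
representations $\delta_k$ of $G_2$, $k\ge1$, where the lowest $O(2)$-type of
$\delta_k$ has highest weight $k+1$.
\end{itemize}
For $\delta\in\D$ and $m\geq1$, let $u(\delta,m)$ be the Langlands quotient of
$\nu^{(m-1)/2}\delta\times\nu^{(m-3)/2}\delta\times\dots\times\nu^{(1-m)/2}\delta$.
It is the character $\delta\circ\det$ if $\delta$ has degree one, and a Speh
representation otherwise. Consider the families
\begin{align*}
E(\delta,m)&=\{\nu^{it}u(\delta,m)\ :\ t\in\R\},\\
Q(\delta,m)&=\{\nu^{it}\big(\nu^{\alpha}u(\delta,m)\times\nu^{-\alpha}u(\delta,m)\big)\ :\
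t\in\R,\ 0<\alpha<\tfrac12\}.
\end{align*}
By work of Vogan and Tadi\'c, every irreducible unitary representation of $G_n$
is a product of members of these families, in a unique way.

We call \emph{essential} the families
\[ E(\delta,m)\quad(m\ne2)\qquad\text{and}\qquad Q(\delta,m)\quad(m\ge2), \]
except that for $F=\R$ we leave out $E(\delta_1,m)$ and $Q(\sgn,m)$ for $m\geq3$.
An \emph{essential monomial} is a formal commutative product
$\kappa=b_1\cdots b_r$ of essential families in which no family $E(\delta,m)$ is
repeated. Its degree is the sum of the degrees of the $b_i$. Let $d(\kappa)$ be
the number of its factors of type $E$ plus twice the number of its factors of
type $Q$, and let $Y_\kappa$ be the set of products
$\pi_1\times\dots\times\pi_r$ with $\pi_i\in b_i$.

\begin{thmA}
Let $\kappa$ run through the essential monomials of degree $n$.
\begin{enumerate}[(i)]
\item The set $Y_\kappa$ is locally closed in $\widehat{G_n}$. The corresponding
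subquotient of $C^*(G_n)$ is Morita-equivalent to $C_0(\R^{d(\kappa)})$, and so
carries a Bott class $\beta_\kappa$.
\item There is a finite chain of ideals $0=I_0\subset\dots\subset I_N=C^*(G_n)$,
whose K-theory groups inject into $\Kth(C^*(G_n))$, such that the $\beta_\kappa$
form a basis of $\bigoplus_c\Kth(I_{c+1})/\Kth(I_c)$. Thus $\Kth_j(C^*(G_n))$ is
free abelian, with a basis indexed by the $\kappa$ for which
$d(\kappa)\equiv j \bmod 2$.
\item The map \eqref{reg} is onto. Its kernel is free abelian, with a basis
indexed by the $\kappa$ that have a factor not of the form $E(\delta,1)$.
\end{enumerate}
\end{thmA}

For instance, the kernel for $GL(4,\R)$ is $\Z^2$ in odd degree and $\Z^6$ in
even degree. With $\chi,\chi'\in\{1,\sgn\}$, the odd classes come from the
characters $E(\chi,4)$. Four even classes come from the degenerate series
$E(\chi,3)E(\chi',1)$, and the last two from Stein's complementary series
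$Q(\chi,2)$. The theorem also covers $SL(n,\C)$ for all $n$, and $SL(n,\R)$ for
odd $n$ (\S\ref{sl}). We do not treat $SL(n,\R)$ for even $n$, or other types of
groups.

The same filtration applies to the completions that lie between the reduced and
full algebras. For $2\le p<\infty$, let $C^*_{L^{p+}}(G_n)$ be the quotient of
$C^*(G_n)$ whose irreducible representations are those with $K$-finite matrix
coefficients in $L^{p+\varepsilon}$ modulo the center, for every $\varepsilon>0$
(see \cite{SW,dLS}).

\begin{thmB}
Let $n\ge3$. The quotient map $C^*_{L^{p+}}(G_n)\to C^*_r(G_n)$ induces an
isomorphism in K-theory if and only if $p(n-3)<2(n-1)$.
\end{thmB}

\paragraph{Contents of this note.}
Section 2 collects the facts we need. Section 3 builds the filtration and
identifies its subquotients. There the use of rank-one projections comes from
\cite{Higson,Afg}, and the use of traces from \cite{Fell,Milicic}. The filtration
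is arranged so that all cancellations take place inside single subquotients.
Section 4 shows that the remaining connecting maps vanish. For this we deform a
product $\sigma_1\times\sigma_2$ to infinity through the representations
$\sigma_1\times\nu^{is}\sigma_2$, $s\geq0$.

\section{Background and notations}

\subsection{Subquotients, projections and correspondences}

We write $G=G_n$ and $A=C^*(G)$, and let $K$ be $O(n)$ or $U(n)$. The algebra $A$
is separable and liminal, so points of $\widehat G$ are closed. For a locally
closed set $Y\subset\widehat G$, we write $A[Y]$ for the subquotient with
spectrum $Y$; the integer $n$ will be clear from $Y$. If $Y'$ is open in $Y$,
then $A[Y']$ is an ideal of $A[Y]$ with quotient $A[Y\setminus Y']$.

Elements of $C^*(K)$ are multipliers of every $A[Y]$. For $\lambda\in\widehat K$,
fix a minimal projection $p_\lambda$ in the corresponding summand of $C^*(K)$.
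The rank of $\pi(p_\lambda)$ is the multiplicity of $\lambda$ in $\pi$.

\begin{lemma}[{\cite[Lemma 6.1]{Higson}}]\label{higson}
Let $D$ be a $C^*$-algebra and $p$ a projection in its multiplier algebra. Suppose
that $\pi(p)$ has rank one for all $\pi\in\widehat D$. Then $\widehat D$ is
Hausdorff, $DpD=D$, and evaluation identifies $pDp$ with $C_0(\widehat D)$. In
particular $\Kth(D)\cong\Kth(C_0(\widehat D))$.
\end{lemma}

By a \emph{correspondence} from $D$ to $B$ we mean a Hilbert $B$-module $\E$ on
which $D$ acts by compact operators. It induces a map $\Kth(D)\to\Kth(B)$. Its
\emph{fiber} at $\sigma\in\widehat B$ is the representation $\E\otimes_BH_\sigma$
of $D$.

\begin{lemma}\label{pullback}
Let $D$ be as in Lemma \ref{higson}, let $X\cong\R^d$, and let
$q:X\to\widehat D$ be continuous and proper. Let $\E$ be a correspondence from $D$
to $C_0(X)$ whose fiber at each $x$ is the irreducible representation $q(x)$.
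Then $\E$ induces the pullback $q^*$ in K-theory.
\end{lemma}

\begin{proof}
The module $p\E$ is a continuous field of one-dimensional Hilbert spaces over
$X$, hence a line bundle, and it is trivial. An element $f$ of
$pDp=C_0(\widehat D)$ acts on it through multiplication by $f\circ q$.
\end{proof}

Let $P$ be a standard parabolic subgroup of $G$, with Levi factor
$L=G_{n_1}\times\dots\times G_{n_r}$. There is a correspondence from $A$ to
$C^*(L)=\bigotimes C^*(G_{n_i})$ whose fiber at
$\sigma_1\otimes\dots\otimes\sigma_r$ is $\sigma_1\times\dots\times\sigma_r$.
Indeed, $A$ maps to $C(G/P)\rtimes G$ because $G/P$ is compact, this crossed
product is Morita-equivalent to $C^*(P)$ \cite{Rieffel}, and $C^*(P)$ maps onto
$C^*(L)$. We call it the \emph{induction correspondence}.

Finally, $G$ is the direct product of $\ker\nu$ and the positive scalars, so
$A\cong C^*(\ker\nu)\otimes C_0(\R)$. For $\sigma\in\widehat G$, the set
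$\ell_\sigma=\{\nu^{it}\sigma:t\in\R\}$ is therefore closed, and
$A[\ell_\sigma]\cong C_0(\R)\otimes\mathbb K(H_\sigma)$.

\subsection{Lowest $K$-types and the unitary dual}

The \emph{norm} of a $K$-type is the length of its highest weight plus $2\rho_c$,
where $2\rho_c$ is the sum of the positive roots of $K$. Lowest $K$-types are
those of minimal norm. A multiset $a$ of pairs $(\delta^{(i)},s_i)\in\D\times\C$
determines a standard module
$\nu^{s_1}\delta^{(1)}\times\dots\times\nu^{s_r}\delta^{(r)}$, in which we order
the factors by decreasing $\operatorname{Re}s_i$. Its Langlands quotient is
denoted $L(a)$. Every irreducible Harish-Chandra module is $L(a)$ for a unique
$a$. We call the multiset $\tau$ of the $\delta^{(i)}$ the \emph{type} of $L(a)$.

\begin{prop}[Vogan \cite{Vogan81,Vogan86}]\label{lkt}
A standard module of type $\tau$ has a single lowest $K$-type $\lambda(\tau)$.
It depends only on $\tau$, has multiplicity one, and occurs in the Langlands
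quotient. The map $\tau\mapsto\lambda(\tau)$ is injective. If $\tau$ consists of
copies of a character $\delta$, then $\lambda(\tau)=\delta\circ\det$. If it
consists of copies of $\delta_k$, then $\lambda(\tau)$ has highest weight
$(k+1,\dots,k+1)$.
\end{prop}

We call the members of the families $E(\delta,m)$ and $Q(\delta,m)$ \emph{atoms}.

\begin{thm}[Vogan \cite{Vogan86}; Tadi\'c \cite{Tadic09}, with \cite{Baruch}]\label{dual}
\leavevmode
\begin{enumerate}[(a)]
\item If $L(a)$ and $L(a')$ are unitary, then $L(a)\times L(a')$ is irreducible
and equivalent to $L(a\cup a')$.
\item The atoms are irreducible and unitarizable, and atoms with different
parameters are inequivalent. The type of an atom consists of $m$ copies of
$\delta$ for $E(\delta,m)$, and of $2m$ copies for $Q(\delta,m)$.
\item Every irreducible unitary representation is a product of atoms, uniquely up
to the order of the factors.
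\end{enumerate}
\end{thm}

The tempered representations are the products of atoms from the families
$E(\delta,1)$.

\subsection{The ends of the complementary series}

Put $J(\delta,m)=\nu^{1/2}u(\delta,m)\times\nu^{-1/2}u(\delta,m)$. Since this is
the end of a complementary series, all its composition factors are unitarizable
\cite{Milicic}. We only need to know which of them are atoms.

\begin{lemma}\label{ends}
The atoms that occur in $J(\delta,m)$ are the following, each with multiplicity
one:
\begin{enumerate}[(a)]
\item $u(\delta,2)$, if $m=1$;
\item $u(\delta_1,m)$, if $F=\R$ and $\delta\in\{1,\sgn\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $S_m=\{\frac{m-1}2,\frac{m-3}2,\dots,\frac{1-m}2\}$ and $S_0=\emptyset$. The
infinitesimal character of $u(\delta,m)$ is
\begin{itemize}
\item the pair $(S_m+\frac k2,\,S_m-\frac k2)$ if $F=\C$ and $\delta=(z/|z|)^k$;
\item the multiset $S_m$ if $F=\R$ and $\delta$ is a character;
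\item the multiset $(S_m+\frac k2)\cup(S_m-\frac k2)$ if $\delta=\delta_k$.
\end{itemize}
Twisting by $\nu^s$ adds $s$ to every entry. So the infinitesimal character of
$J(\delta,m)$ is obtained on replacing $S_m$ by $S_{m+1}\cup S_{m-1}$. Its entries
lie in $\frac12\Z$, and an atom that occurs must therefore be some
$u(\delta',m')$. Also, the $K$-types of $J(\delta,m)$ occur in a standard module
whose type $\tau$ consists of $2m$ copies of $\delta$. If $\delta'\neq\delta$,
Proposition \ref{lkt} shows that the lowest $K$-type of $u(\delta',m')$ has
strictly larger norm than $\lambda(\tau)$. Call this the norm condition.

If $F=\C$, then $m'=2m$. Comparing sums of entries gives $\delta'=\delta$, and
comparing largest entries gives $m=1$.

Suppose $F=\R$ and $\delta$ is a character. If $\delta'$ is a character, then
$\delta'=\delta$ by the norm condition, $m'=2m$, and the largest entries give
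$m=1$. If $\delta'=\delta_{k'}$, then $m'=m$ and the largest entries give $k'=1$.

Suppose $\delta=\delta_k$. The norm condition forces $\delta'=\delta_{k'}$ with
$k'\ge k$. Then $m'=2m$, and the largest entries give $k'=k+1-m$. Hence $m=1$ and
$\delta'=\delta$.

Conversely, $u(\delta,2)$ is the Langlands quotient of $J(\delta,1)$, so it occurs
once. For $F=\R$, the Speh representation $u(\delta_1,m)$ is a composition factor
of the degenerate series $J(1,m)$ \cite{SS}. It occurs once, because $J(1,m)$
restricts to $K$ as the multiplicity-free space of functions on a Grassmannian.
Twisting by $\sgn\circ\det$ fixes $u(\delta_1,m)$ and takes $J(1,m)$ to
$J(\sgn,m)$.
\end{proof}

\section{Distinguished subquotients of the full $C^*$-algebra}

\subsection{Blocks and heights}

We attach certain atoms from Lemma \ref{ends} to a complementary series that ends
on them. Put
\[ P(\delta)=Q(\delta,1)\cup E(\delta,2),\qquad
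P_m=Q(\sgn,m)\cup E(\delta_1,m)\quad(F=\R,\ m\ge3). \]
The atoms are then partitioned into \emph{blocks} of three kinds. Each block $b$
has a parameter space $\Omega_b$ and a \emph{height} $h(b)$:
\begin{center}
\begin{tabular}{lllc}
kind & blocks & $\Omega_b$ & $h(b)$\\ \hline
open strips & the essential $Q(\delta,m)$ & $\R\times(0,\frac12)$ & 3\\
half-open strips & $P(\delta)$, $P_m$ & $\R\times(0,\frac12]$ & 4\\
lines & the essential $E(\delta,m)$ & $\R$ & 5
\end{tabular}
\end{center}
Write $\pi(z)$ for the atom with parameter $z\in\Omega_b$. In a half-open strip,
$\pi(t,\frac12)$ is $\nu^{it}u(\delta,2)$ or $\nu^{it}u(\delta_1,m)$.

The height of an irreducible unitary representation is the sum of the heights of
its atoms. Thus $h(\pi\times\pi')=h(\pi)+h(\pi')$. The values in the table are
chosen so that the representations which are not atoms are those with $h\ge6$.

Let $\overline\Omega_b$ be $\R$ for a line and $\R\times[0,\frac12]$ for a strip.
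For $z\in\overline\Omega_b$ we define a representation $I(z)$ of finite length.
For a line, $I(z)=\pi(z)$. For a strip containing $Q(\delta,m)$,
\[ I(t,\alpha)=\nu^{it}\big(\nu^\alpha u(\delta,m)\times\nu^{-\alpha}u(\delta,m)\big). \]

A \emph{monomial} is a formal commutative product $\kappa=b_1\cdots b_r$ of
blocks. It is essential when it has no half-open strip and no repeated line. Put
\[ h(\kappa)=\sum h(b_i),\qquad \Omega_\kappa=\prod\Omega_{b_i},\qquad
\overline\Omega_\kappa=\prod\overline\Omega_{b_i}. \]
For $z=(z_i)$ put $I(z)=I(z_1)\times\dots\times I(z_r)$, and if
$z\in\Omega_\kappa$ put $\pi(z)=\pi(z_1)\times\dots\times\pi(z_r)$. Let
$Y_\kappa=\pi(\Omega_\kappa)$, and let $W_\kappa$ be the group of permutations of
equal factors of $\kappa$. By Theorem \ref{dual}, the sets $Y_\kappa$ with
$\kappa$ of degree $n$ partition $\widehat{G_n}$, and $\pi$ induces a bijection
$\Omega_\kappa/W_\kappa\to Y_\kappa$.

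\begin{example}
For $GL(2,\R)$ the monomials are $P(\chi)$, $E(\delta_k,1)$ and
$E(\chi,1)E(\chi',1)$, with $\chi,\chi'\in\{1,\sgn\}$. Their heights are $4$, $5$
and $10$. The block $P(1)$ consists of the spherical complementary series and the
characters $\nu^{it}$. Its boundary consists of the discrete series
$E(\delta_1,1)$ and part of the principal series, all of greater height.
\end{example}

\begin{lemma}\label{factors}
Let $z\in\overline\Omega_\kappa$. The composition factors of $I(z)$ are
unitarizable. If $z\in\Omega_\kappa$, then $\pi(z)$ occurs exactly once. All other
composition factors have height greater than $h(\kappa)$.
\end{lemma}

\begin{proof}
Suppose first that $\kappa$ is a single block. Only strips, at $\alpha=0$ and
$\alpha=\frac12$, need attention. At $\alpha=0$ the representation is irreducible
and is not an atom. At $\alpha=\frac12$ we apply Lemma \ref{ends}, up to the twist
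by $\nu^{it}$. For an open strip, the only possible atom is $u(\delta_1,m)$ with
$m\geq2$, of height $4$. For $P(\delta)$ the atoms are $u(\delta,2)$ and possibly
$\delta_1$, which has height $5$. For $P_m$ the only atom is $u(\delta_1,m)$. The
factors which are not atoms have height at least $6$.

In general, induction is exact and products of irreducible unitary
representations are irreducible. So the factors of $I(z)$ are the products of
factors of the $I(z_i)$, and we conclude by the additivity of $h$.
\end{proof}

\subsection{Ideals associated with the height}

Fix a monomial $\kappa$ of degree $n$. Let $e\in C^*(K)$ be the isotypic
projection for a finite set of $K$-types. For $a\in eAe$ and
$z\in\overline\Omega_\kappa$, put
\[ \Theta_a(z)=\sum_\sigma\tr\sigma(a), \]
where $\sigma$ runs through the composition factors of $I(z)$, with multiplicity.
The dimension $r_e$ of $eI(z)$ does not depend on $z$, and
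$|\Theta_a(z)|\le r_e\|a\|$.

\begin{lemma}\label{trace}
The function $\Theta_a$ belongs to $C_0(\overline\Omega_\kappa)$.
\end{lemma}

\begin{proof}
By the above bound, we may assume that $a=f$ lies in $eC_c^\infty(G)e$. In the
compact picture, $\Theta_f(z)$ is the trace of an operator on a fixed
finite-dimensional space which depends continuously on $z$. The Casimir element
$\omega$ acts on $I(z)$ by a scalar $c(z)$, and $|c(z)|\to\infty$ as
$z\to\infty$. Since $c\,\Theta_f=\Theta_{\omega f}$ is bounded, $\Theta_f$
vanishes at infinity.
\end{proof}

\begin{lemma}\label{closed}
For a closed set $C\subset\overline\Omega_\kappa$, the set $S(C)$ of all
composition factors of the $I(z)$, $z\in C$, is closed in $\widehat G$.
\end{lemma}

\begin{proof}
Suppose $\sigma_j\to\sigma$, where $\sigma_j$ is a factor of $I(z_j)$, $z_j\in C$,
and $\sigma\notin S(C)$. We may assume that $z_j$ tends to infinity or to some
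$z\in C$. Choose $a\ge0$ in $A$ with $\sigma(a)\ne0$. In the second case, choose
it to vanish on the factors of $I(z)$, which form a closed set not containing
$\sigma$. Replacing $a$ by $eae$ for a large enough $e$, we may assume
$a\in eAe$. In both cases $\|\sigma_j(a)\|\le\Theta_a(z_j)\to0$ by Lemma
\ref{trace}. This contradicts the lower semicontinuity of the norm on
$\widehat G$.
\end{proof}

\begin{prop}\label{filtration}
If $\Sigma$ is any set of monomials of degree $n$ and height $c$, then
$\{h>c\}\cup\bigcup_{\kappa\in\Sigma}Y_\kappa$ is closed in $\widehat G$.
\end{prop}

\begin{proof}
The representations which contain a given $K$-type $\lambda$ form an open set, and
these sets cover $\widehat G$. The lowest $K$-type of such a representation has
norm at most that of $\lambda$. By Proposition \ref{lkt} only finitely many types
occur, so the open set meets only finitely many $Y_\kappa$. Thus the partition
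into the $Y_\kappa$ is locally finite. By Lemmas \ref{factors} and \ref{closed},
the closure of $Y_\kappa$ is contained in $Y_\kappa\cup\{h>h(\kappa)\}$. The
result follows.
\end{proof}

In particular, the $I_c=A[h<c]$ form a chain of ideals, with $I_0=0$ and $I_c=A$
for $c>5n$. Each $Y_\kappa$ is open and closed in its level set, so
\begin{equation}\label{sum}
I_{c+1}/I_c=A[h=c]=\bigoplus_{h(\kappa)=c}A[Y_\kappa].
\end{equation}
We write $Z_\kappa$ for the closed set $Y_\kappa\cup\{h>h(\kappa)\}$.

\subsection{Morita-equivalence with a commutative algebra}

\begin{prop}\label{morita}
The bijection $\Omega_\kappa/W_\kappa\to Y_\kappa$ is a homeomorphism, and
$D=A[Y_\kappa]$ is Morita-equivalent to $C_0(Y_\kappa)$. If $\kappa$ has no factor
$P_m$, then Lemma \ref{higson} applies to $D$, with the projection attached to a
lowest $K$-type.
\end{prop}

\begin{proof}
View $D$ as an ideal of $A[Z_\kappa]$. Let $a\in eDe$ be positive, and lift it to
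$eAe$. It vanishes on $\{h>h(\kappa)\}$, so Lemma \ref{factors} gives
\[ \tr\pi(z)(a^k)=\Theta_{a^k}(z)\qquad(z\in\Omega_\kappa,\ k\geq1). \]
These are continuous functions of $z$, and $\pi(z)(a)$ has rank at most $r_e$. By
Newton's identities, its eigenvalues vary continuously with $z$.

The sets $\{\sigma:\sigma(a)\ne0\}$, for varying $e$ and $a$, form a basis of the
topology of $Y_\kappa$. Hence $\pi:\Omega_\kappa\to Y_\kappa$ is continuous. If
$C$ is closed in $\Omega_\kappa$, and $\overline C$ is its closure in
$\overline\Omega_\kappa$, then $\pi(C)=S(\overline C)\cap Y_\kappa$ by Lemma
\ref{factors}. Hence $\pi$ is a closed map, by Lemma \ref{closed}. This proves the
first assertion.

If $\kappa$ has no factor $P_m$, all representations in $Y_\kappa$ have the same
type $\tau$, by Theorem \ref{dual}. By Proposition \ref{lkt}, the projection
$p_{\lambda(\tau)}$ has rank one in each of them, and Lemma \ref{higson} applies.

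Along $P_m$ the lowest $K$-type jumps, and we argue locally. Fix
$z_0\in\Omega_\kappa$ and let $\lambda$ be the lowest $K$-type of $\pi(z_0)$. As
$\pi(z_0)(D)$ is the algebra of compact operators, there is a positive
$a\in p_\lambda Dp_\lambda$ such that $\pi(z_0)(a)$ is the rank-one projection
$\pi(z_0)(p_\lambda)$. For $z$ near $z_0$, the operator $\pi(z)(a)$ has one
eigenvalue above $\frac23$, and all the others are below $\frac13$. Functional
calculus produces an element of $D$ which is a rank-one projection near $z_0$.
Since $Y_\kappa$ is Hausdorff, $D$ has continuous trace \cite[\S4.5]{Dixmier}.

The space $Y_\kappa$ is a product of symmetric powers of convex sets, so it is
contractible and $H^3(Y_\kappa,\Z)=0$. By the Dixmier-Douady theorem
\cite[Ch.~5]{RW}, $D$ is Morita-equivalent to $C_0(Y_\kappa)$.
\end{proof}

\begin{cor}\label{strata}
If $\kappa$ is essential, then $Y_\kappa\cong\R^{d(\kappa)}$, and
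$\Kth(A[Y_\kappa])$ is infinite cyclic, of parity $d(\kappa)$. Otherwise
$\Kth(A[Y_\kappa])=0$.
\end{cor}

\begin{proof}
An open strip is homeomorphic to $\C$, and $\operatorname{Sym}^k\C\cong\C^k$.
This proves the first assertion. For $k\ge2$ we have
$\operatorname{Sym}^k\R\cong\R\times[0,\infty)^{k-1}$. A half-open strip is
homeomorphic to $\R\times[0,\infty)$, and each of its symmetric powers splits off
a factor $[0,\infty)$, given by the least of the second coordinates. So if
$\kappa$ is not essential, $Y_\kappa$ has a direct factor $[0,\infty)$, and
$C_0(Y_\kappa)$ is contractible.
\end{proof}

\section{Parabolic induction and the connecting maps}

It remains to see that the Bott classes of Corollary \ref{strata} survive in the
whole algebra. We do this for single blocks, then pass to products.

\subsection{The case of a single block}

Let $T=\{h\ge6\}$, the closed set of representations of $G$ that are not atoms.

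\begin{lemma}\label{halfplane}
For $\sigma\in T$, the restriction map $\Kth(A[T])\to\Kth(A[\ell_\sigma])$ is zero.
\end{lemma}

\begin{proof}
Write $\sigma=\sigma_1\times\sigma_2$, with both factors of positive degree. The
representations $\nu^{it}\sigma_1\otimes\nu^{i(t+s)}\sigma_2$, for $t\in\R$ and
$s\ge0$, form a closed subset of the dual of a Levi subgroup. The corresponding
quotient algebra is Morita-equivalent to $C_0(\R\times[0,\infty))$. The induction
correspondence thus gives a correspondence from $A$ to $C_0(\R\times[0,\infty))$.
Its fibers $\nu^{it}(\sigma_1\times\nu^{is}\sigma_2)$ lie in $T$, so the action of
$A$ factors through $A[T]$. Over $s=0$ it factors through $A[\ell_\sigma]$. We
obtain a commutative square
\[ \begin{array}{ccc}
\Kth(A[T])&\longrightarrow&\Kth\big(C_0(\R\times[0,\infty))\big)\\
\downarrow&&\downarrow\\
\Kth(A[\ell_\sigma])&\longrightarrow&\Kth(C_0(\R)).
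\end{array} \]
The upper right group is zero. The lowest $K$-type is constant on $\ell_\sigma$,
so the bottom arrow is an isomorphism by Lemma \ref{pullback}.
\end{proof}

\begin{lemma}\label{block}
Let $b$ be a line or an open strip. There is a closed set $X_b\supset b$, with
$h>h(b)$ on $X_b\setminus b$, such that $\Kth(A[b])\to\Kth(A[X_b])$ is injective.
\end{lemma}

\begin{proof}
A line is closed, and we take $X_b=b$.

Let $b=Q(\delta,m)$ be an open strip, so that $m\ge2$. If no atom occurs in
$J(\delta,m)$, put $O=b$. Otherwise the only atom that occurs is $u(\delta_1,m)$.
It lies in a half-open strip $b'$, namely $P(\delta_1)$ if $m=2$ and $P_m$ if
$m\geq3$, and we put $O=b\cup b'$. By Lemma \ref{ends}, no atom outside $b'$ occurs
in a representation $I(z)$ with $z\in\overline\Omega_{b'}$. So in both cases Lemma
\ref{closed} shows that $O\cup\Lambda$ is closed, where $\Lambda$ is the union of
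the sets $\ell_\sigma$, for $\sigma$ in a finite subset of $T$. (Take the factors,
other than atoms, that occur at $t=0$ on the edges of the strips.)

Put $X_b=O\cup T$, a closed set in which $O$ is open. Mapping the extension
$0\to A[O]\to A[X_b]\to A[T]\to0$ to the extension
$0\to A[O]\to A[O\cup\Lambda]\to A[\Lambda]\to0$, we see that the connecting map
of the former factors as
\[ \Kth(A[T])\to\Kth(A[\Lambda])\to\Kth(A[O]). \]
The algebra $A[\Lambda]$ is a finite direct sum of algebras $A[\ell_\sigma]$, so the
first arrow vanishes by Lemma \ref{halfplane}. Hence
$\Kth(A[O])\to\Kth(A[X_b])$ is injective.

Finally, if $O\neq b$, then $b'$ is closed in $O$ and $\Kth(A[b'])=0$ by Corollary
\ref{strata}. So $\Kth(A[b])\to\Kth(A[O])$ is an isomorphism.
\end{proof}

\subsection{The case of an essential monomial}

\begin{prop}\label{inject}
For every monomial $\kappa$, the map $\Kth(A[Y_\kappa])\to\Kth(A[Z_\kappa])$ is
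injective.
\end{prop}

\begin{proof}
By Corollary \ref{strata} we may assume that $\kappa=b_1\cdots b_r$ is essential.
Put
\[ B=\bigotimes_iA[X_{b_i}],\qquad B_0=\bigotimes_iA[b_i]. \]
Then $B$ is a quotient of the $C^*$-algebra of a Levi subgroup, and $B_0$ is an
ideal of $B$. These algebras are separable and of type I. By Lemma \ref{block} and
the K\"unneth theorem \cite{Schochet}, the map $\Kth(B_0)\to\Kth(B)$ is injective
after tensoring with $\mathbb Q$.

Let $\E$ be the correspondence from $A$ to $B$ given by induction. Its fibers are
the irreducible representations $\sigma_1\times\dots\times\sigma_r$ with
$\sigma_i\in X_{b_i}$. If every $\sigma_i$ lies in $b_i$, this product lies in
$Y_\kappa$. Otherwise its height is greater than $h(\kappa)$. So the action of $A$
on $\E$ factors through $A[Z_\kappa]$. Moreover the ideal $A[Y_\kappa]$ acts by zero
on $\E/\E B_0$, and therefore by compact operators on the Hilbert $B_0$-module
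$\E B_0$. We obtain a commutative square
\[ \begin{array}{ccc}
\Kth(A[Y_\kappa])&\longrightarrow&\Kth(B_0)\\
\downarrow&&\downarrow\\
\Kth(A[Z_\kappa])&\longrightarrow&\Kth(B).
\end{array} \]

By Proposition \ref{morita}, $B_0$ is Morita-equivalent to $C_0(\Omega_\kappa)$, and
$\Omega_\kappa\cong\R^{d(\kappa)}$. The same proposition allows us to apply Lemma
\ref{pullback} to $A[Y_\kappa]$. The top arrow is thus the pullback along the
quotient map $\Omega_\kappa\to\Omega_\kappa/W_\kappa$. This is a product of copies
of the identity of $\R$ and of maps $\C^k\to\operatorname{Sym}^k\C\cong\C^k$, which
are proper of degree $k!$. So the top arrow is multiplication by $\pm|W_\kappa|$
on $\Z$. The composite $\Z=\Kth(A[Y_\kappa])\to\Kth(B)$ is therefore injective, and
so is the left arrow.
\end{proof}

\subsection{Proof of Theorem A}\label{proofA}

Part (i) is contained in Proposition \ref{morita} and Corollary \ref{strata}.

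Let $h(\kappa)=c$. The quotient map $A[h\ge c]\to A[Z_\kappa]$ restricts on the ideal
\eqref{sum} to the projection onto the summand $A[Y_\kappa]$. By Proposition
\ref{inject}, the map $\Kth(A[h=c])\to\Kth(A[h\ge c])$ is then injective in both
degrees. The six-term sequence therefore reduces to
\begin{equation}\label{short}
0\to\bigoplus_{h(\kappa)=c}\Kth(A[Y_\kappa])\to\Kth(A[h\ge c])\to\Kth(A[h>c])\to0.
\end{equation}
It follows that $\Kth(A)\to\Kth(A/I_c)$ is onto for every $c$. Hence $\Kth(I_c)$
injects into $\Kth(A)$, and $\Kth(I_{c+1})/\Kth(I_c)$ is the first term of
\eqref{short}. With Corollary \ref{strata}, this proves (ii).

Let $V\subset\widehat G$ be the open set of non-tempered representations, so that
$A[V]$ is the kernel of $A\to C^*_r(G)$. It is the union of the $Y_\kappa$ for which
$\kappa$ has a factor not of the form $E(\delta,1)$. The map
$\Kth(A[V\cap\{h=c\}])\to\Kth(A[V\cap\{h\ge c\}])$ is injective, since its composite
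with the map to $\Kth(A[h\geq c])$ is injective. So there are short exact sequences
like \eqref{short} for $A[V]$, and they map to those for $A$. By descending
induction on $c$, the group $\Kth(A[V])$ is free on the essential monomials with
$Y_\kappa\subset V$, and it injects into $\Kth(A)$. The six-term sequence for
$A\to C^*_r(G)$ now gives (iii). \qed

\subsection{Special linear groups}\label{sl}

The algebra $A$ is a direct sum over the characters of the scalar subgroup
$\{\pm1\}$ or $U(1)$. Each $Y_\kappa$ is connected, so it belongs to a single
summand, and Theorem A holds summand by summand.

For $F=\R$ and odd $n$, the summand for the trivial character is
$C^*(SL(n,\R))\otimes C_0(\R)$. For $F=\C$, the sum of the summands for the
characters $z^k$, $0\le k<n$, is $C^*(SL(n,\C))\otimes C_0(\R)$. The K-theory of the
full $C^*$-algebras of these special linear groups is therefore free on the
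essential monomials with the indicated central characters, and $\kappa$ contributes
in degree $d(\kappa)-1$.

For $SL(3,\R)$ and $SL(3,\C)$, the kernel of \eqref{reg} is $\Z$, and it comes from
the trivial representation. For $SL(n,\C)$ with $n\ge4$, it has infinite rank.

\subsection{Proof of Theorem B}

For $\sigma=L(a)$, let $x(\sigma)\in\R^n$ list the numbers $\operatorname{Re}s_i$ in
decreasing order, each repeated $\deg\delta^{(i)}$ times. Put $\theta=1-2/p$. We use
two known facts. The spectrum $U_\theta$ of $C^*_{L^{p+}}(G)$ is closed
\cite{SW,dLS}. And by the integrability criterion in terms of leading exponents
\cite[Ch.~VIII]{Knapp}, it consists of the unitary $\sigma$ such that
\begin{equation}\label{dominance}
x_1(\sigma)+\dots+x_k(\sigma)\le\theta\,\frac{k(n-k)}2\qquad(1\le k<n).
\end{equation}
The inequality in Theorem B is equivalent to $\theta<2/(n-1)$.

Suppose $\theta<2/(n-1)$, so that $x_1\leq\theta(n-1)/2<1$ on $U_\theta$. Let
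$Y_\kappa\subset V$, and suppose $Y=Y_\kappa\cap U_\theta$ is not empty. The factors
of $\kappa$ must be of the form $E(\delta,1)$, $P(\delta)$ or $Q(\delta,2)$, and at
least one is a strip. On $Y$, the coordinate $\alpha$ of any factor $Q(\delta,2)$
stays away from $\frac12$. So a subset of $Y$ is relatively compact exactly when its
$t$-coordinates are bounded and its $\alpha$-coordinates stay away from $0$.

For $0<s\le1$, let $\phi_s$ multiply all the $\alpha$-coordinates by $s$. This
replaces $x$ by a convex combination of its permutations, so it preserves
\eqref{dominance} and maps $Y$ to itself. The map $(s,y)\mapsto\phi_s(y)$ is proper
on $[s_0,1]\times Y$ for each $s_0>0$. For $f\in C_0(Y)$, the function
$f\circ\phi_s$ tends to $0$ uniformly as $s\to0$. Hence $C_0(Y)$ is contractible,
and $\Kth(A[Y])=0$ by Proposition \ref{morita}. Filtering by the height gives
$\Kth(A[V\cap U_\theta])=0$. This algebra is the kernel of
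$C^*_{L^{p+}}(G)\to C^*_r(G)$, so that map is an isomorphism in K-theory.

Suppose now $\theta\ge2/(n-1)$. Let $\kappa$ be the product of $E(1,3)$ with distinct
lines $E(\delta,1)$ of total degree $n-3$. It is essential. On $Y_\kappa$ we have
$x=(1,0,\dots,0,-1)$, so $Y_\kappa\subset V\cap U_\theta$. All factors of $\kappa$ are
lines, so $Y_\kappa$ is closed by Lemma \ref{closed}. By the exact sequences for
$A[V]$ in \S\ref{proofA}, some class in $\Kth(A[V])$ restricts to $\beta_\kappa$ on
$Y_\kappa$. Its image in $\Kth(C^*_{L^{p+}}(G))$ is nonzero, since it still restricts
to $\beta_\kappa$. Its image in $\Kth(C^*_r(G))$ is zero. \qed

\end{document}
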